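\documentclass[reqno,12pt,oneside]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[top=3cm,bottom=2.5cm,left=2.5cm,right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

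\begin{document}

\title[Generic analytic rigidity]{Generic analytic rigidity\\ of multicritical circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Khanin and Teplinsky, two real-analytic critical circle maps with the same irrational rotation number and the same criticality are $C^1$ conjugate. For almost every rotation number the conjugacy is $C^{1+\alpha}$, but Avila found pairs for which it is not. We prove that for an explicit residual set of rotation numbers, \emph{every} $C^{1+\alpha}$ conjugacy between real-analytic multicritical circle maps is \emph{real-analytic} (Theorem \ref{ThmA}). The same holds for any prescribed modulus of continuity, on a residual set that depends on the modulus (Theorem \ref{ThmB}). For such rotation numbers the $C^1$ rigidity theorem is therefore sharp for every pair of maps that are not analytically conjugate, for instance for the Arnold map and the cubic Blaschke product. The proof relies on a H\"older estimate for undoing renormalization, which is uniform in the combinatorics. As a by-product we show that, for every irrational rotation number, conjugacies in a suitable Gevrey class are analytic (Theorem \ref{ThmC}).
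\end{abstract}

\maketitle

\section{Introduction}

Two real-analytic circle homeomorphisms with the same irrational rotation number differ by a continuous change of coordinates. How regular can this change of coordinates be without being analytic? For diffeomorphisms, Diophantine rotation numbers force analyticity, while Liouville rotation numbers leave room for intermediate degrees of smoothness \cite{HerIHES}. Our goal is to show that critical points reverse these roles. For almost every rotation number, non-analytic $C^{1+\alpha}$ conjugacies between critical circle maps are the rule. For a generic rotation number they do not exist at all. Precise statements are given in Sections \ref{secmulti} and \ref{secuni}, after some background.

\subsubsection*{Rigidity} In this paper a \emph{multicritical circle map} is an orientation-preserving \emph{real-analytic} homeomorphism of $S^1=\R/\Z$ with at least one critical point. It is \emph{unicritical} if it has only one. Rotation numbers are always irrational, so these maps are topologically conjugate to rotations \cite{Yoc}. A conjugacy that matches the critical points of two such maps is quasisymmetric \cite{EdF}. One that does not match them typically is not, as de Faria and Guarino proved in \cite{dFG}. Their paper singles out two basic questions about conjugacies of the first kind: whether they are $C^1$, and whether they can be better than $C^1$.

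For unicritical maps with the same criticality, the first question has a positive answer for all rotation numbers \cite{KT}; see \cite{GMdM} for finite smoothness. The second has a positive answer for almost all rotation numbers, where the conjugacy is $C^{1+\alpha}$ \cite{dFdM1,dFdM2,KY}. It is also always $C^{1+\alpha}$ at the critical point \cite{KY}. For bi-cubic maps of bounded type, see \cite{GY}.

\subsubsection*{Flexibility} For other rotation numbers the answer to the second question can be negative. De Faria and de Melo \cite{dFdM1} constructed $C^\infty$ pairs that are not $C^{1+\alpha}$ conjugate for any $\alpha>0$, and Avila \cite{Av} constructed analytic ones by perturbing parabolic maps. These examples are the closest earlier work. They show that \emph{some} pairs fail to be $C^{1+\alpha}$ conjugate. We determine, for a generic rotation number, exactly \emph{which} pairs do.

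\subsection{Statements for multicritical maps}\label{secmulti}
Let $q_n=q_n(\rho)$ be the denominators of the convergents of $\rho$, and put
\[
\LL=\Big\{\rho\in(0,1)\setminus\mathbb{Q}:\ \limsup_{n\to\infty}\frac{\log\log q_n}{n}=\infty\Big\}.
\]
This is a residual set of Liouville numbers. It contains Brjuno numbers, such as those with $q_{n+1}\asymp q_n^{\,n+1}$. By a \emph{conjugacy of class} $C^1$ (or better) we always mean an orientation-preserving diffeomorphism $h$ of that class with $h\circ f=g\circ h$.

\begin{maintheorem}[Analytic rigidity]\label{ThmA}
Let $f$ and $g$ be multicritical circle maps with rotation number in $\LL$. Every conjugacy between $f$ and $g$ of class $C^{1+\alpha}$, $\alpha>0$, is real-analytic.
\end{maintheorem}

No assumption is made on the number, the orders or the relative positions of the critical points. The proof does not use convergence of renormalization.

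\begin{remark}\label{remarc}
It is enough that $h$ be a $C^1$ conjugacy whose derivative is H\"older on some arc. Indeed, this property passes from a neighbourhood of $f(x)$ to a neighbourhood of $x$ (see \eqref{root}), and every forward orbit is dense.
\end{remark}

H\"older continuity plays no special role. A \emph{modulus of continuity} is a concave homeomorphism $\omega$ of $[0,\infty)$, normalized by $\omega(1)=1$. We write $h\in C^{1+\omega}$ if $|h'(x)-h'(y)|\le C\omega(|x-y|)$.

\begin{maintheorem}\label{ThmB}
For each modulus of continuity $\omega$ there is a residual set $\LL_\omega\subset(0,1)$ with the following property. Every conjugacy of class $C^{1+\omega}$ between multicritical circle maps with rotation number in $\LL_\omega$ is real-analytic.
\end{maintheorem}

With more regularity, the arithmetic condition disappears. Recall that $h$ has \emph{Gevrey class} $s$ if $|h^{(j)}|\le L^{j+1}j!^{\,s}$ for some $L$ and all $j\geq1$. For $s>1$ this class is not quasi-analytic.

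\begin{maintheorem}\label{ThmC}
Let $f$ and $g$ be multicritical circle maps with any irrational rotation number. There exists $s>1$ such that every conjugacy between $f$ and $g$ of Gevrey class $s$ is real-analytic.
\end{maintheorem}

\subsection{Statements for unicritical maps}\label{secuni}
The two standard models with a cubic critical point are the Arnold map $x\mapsto x+s-\frac1{2\pi}\sin2\pi x$ and the Blaschke product $z\mapsto e^{2\pi it}z^2(z-3)/(1-3z)$ on the unit circle.

\begin{coro}\label{coromodels}
Let $\rho\in\LL$. The Arnold map and the Blaschke product with rotation number $\rho$ are $C^1$ conjugate, but the derivative of the conjugacy is not H\"older continuous on any arc.
\end{coro}

Fix $r>0$ and an odd integer $d\ge3$. Let $\mathcal T_\rho$ be the set of unicritical maps $f$ with rotation number $\rho$ and a critical point of order $d$ at $0$, such that $f-\id$ is holomorphic and bounded on $\{|\im z|<r\}$. With the uniform metric on that strip, $\mathcal T_\rho$ is a Baire space.

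\begin{coro}\label{coromeagre}
Let $\rho\in\LL$. The space $\mathcal T_\rho$ is a single $C^1$ conjugacy class, whereas each of its $C^{1+\alpha}$ conjugacy classes is meagre. In particular there are uncountably many of the latter.
\end{coro}

Analytic classes are in fact meagre for every $\rho$ (Proposition \ref{propmeagre}). So the conclusion of Theorem \ref{ThmA} is false for almost every rotation number. We do not know the exact boundary between the two behaviours, and our method does not answer the following questions.

\begin{question}
Does Theorem \ref{ThmA} hold for all Liouville numbers? Does it hold as soon as $(\log q_n)/n$ is unbounded?
\end{question}

\begin{question}
Is every $C^\infty$ conjugacy between multicritical circle maps analytic?
\end{question}

\subsection{Brief summary}
Some atom of the $n$-th dynamical partition has length at most $1/q_{n+1}$, and on it $h$ is very nearly affine. Carrying the affine approximation to the critical point gives a holomorphic map that almost conjugates the $n$-th renormalizations of $f$ and $g$, with an error that is a power of $1/q_{n+1}$. We then undo the renormalizations one at a time. For a H\"older derivative, each step replaces the error $\varepsilon$ by $C\varepsilon^\gamma$, with $C$ and $\gamma$ independent of the partial quotients. When $\rho\in\LL$, the error left at a fixed level is arbitrarily small.

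The estimate for one step is in the spirit of the quantitative injectivity of unimodal renormalization in \cite{AMdM}. The gain obtained from a root at the critical point is the one behind the complex bounds of \cite{Yam,dFdM2}. The idea that a critical point removes the flow symmetry of a parabolic map appears, for centralizers, in \cite{ACE}.

In \S\ref{secprelim} we fix notation and recall some tools. In \S\ref{seccomplex} we extend long iterates and their inverses to the complex plane. Approximate conjugacies are introduced in \S\ref{secapprox}, and the key estimate (Proposition \ref{propdescent}) is proved in \S\ref{secgate}. Theorems \ref{ThmA}, \ref{ThmB} and \ref{ThmC} are proved in \S\ref{secproofs}, and the two corollaries in \S\ref{seccoros}.

\section{Multicritical circle maps}\label{secprelim}

\subsection{Combinatorics and partitions}
Let $f$ be a multicritical circle map with $N$ critical points, invariant measure $\mu$ and rotation number $\rho=[a_0,a_1,\dots]$, so that $q_{k+1}=a_kq_k+q_{k-1}$. We place at $0$ a critical point, of order $d\geq3$. Writing $[a,b]$ for the short arc between $a$ and $b$ in either order, we put
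\begin{gather*}
F_k=f^{q_k},\qquad x_k=F_k(0),\qquad y_k=F_k^{-1}(0),\\
I_k=[0,x_k],\qquad Y_k=[y_k,0],\qquad V_k=I_{k-1}\cup Y_{k-1}.
\end{gather*}
In the coordinate given by $\mu$, the map $F_k$ is the translation by $(-1)^k\delta_k$, where $\delta_k=\mu(I_k)$ and $\delta_{k-1}=a_k\delta_k+\delta_{k+1}$. In particular
\begin{equation}\label{comb}
F_k(Y_k)=I_k,\qquad I_{k+1}\subset Y_k\subset I_{k-1},\qquad F_{k+1}=F_{k-1}\circ F_k^{a_k}.
\end{equation}
The dynamical partition $\mathcal P_k$ consists of the long atoms $f^i(I_k)$, $0\le i<q_{k+1}$, and the short atoms $f^i(I_{k+1})$, $0\le i<q_k$. Two short atoms are never adjacent. The following result of Herman and \'Swi\c{a}tek is proved in \cite[\S3]{EdF}.

\begin{theorem}[The real bounds]\label{realbounds}
There exists $C=C(f)$ such that $|I|\le C|J|$ for all $k$ and all adjacent atoms $I,J$ of $\mathcal P_k$.
\end{theorem}

Put $\ell_k=|I_k|$. Theorem \ref{realbounds} and \eqref{comb} give, for some $\lambda_0<1$,
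\begin{equation}\label{scales}
\ell_k\asymp\ell_{k+1}\asymp|Y_k|\asymp|V_k|,\qquad \ell_{k+2}\le\lambda_0\ell_k .
\end{equation}

\subsection{Charts and conventions}
Until the end of \S\ref{secgate} we fix a conjugacy $h\in C^{1+\omega}$ between $f$ and $g$, and write $G_k=g^{q_k}$. If $p$ is a critical point of $f$ of order $e$, then $h(p)$ is a critical point of $g$ of the same order. Choose analytic charts centred at $p$ and $h(p)$ in which $f(z)=f(p)+z^e$ and $g(z)=g(h(p))+z^e$. In these charts
\begin{equation}\label{root}
h(z)=z\left(\frac{\hat h(z^e)}{z^e}\right)^{1/e},\qquad\text{where }\hat h(y)=h(f(p)+y)-h(f(p)).
\end{equation}
Points near $0$ and $h(0)$, and the lengths $\ell_k$, will always be expressed in such charts. We multiply the chart at $h(0)$ by a constant so that $h'(0)=1$.

Working \emph{in units of} $\ell_k$ means conjugating by $z\mapsto z/\ell_k$. In these units $h\to\id$ in $C^1$ on compact intervals as $k\to\infty$, and $h'$ still has modulus of continuity $C\omega$.

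We write $\D(r)=\{|z|<r\}$, and $X^\delta$ for the open $\delta$-neighbourhood of $X$ in $\C$. A holomorphic map is \emph{real} if it commutes with complex conjugation. It is \emph{symmetric} if $\Phi(\zeta z)=\zeta\Phi(z)$ near $0$, where $\zeta=e^{2\pi i/d}$. The letters $C,c>0$ and $\gamma\in(0,1)$ denote constants that may change from line to line. They may depend on $f,g,h,\omega$ and on previously fixed constants, but never on $k$, $m$ or $\varepsilon$. Errors $\varepsilon$ are at most $1$.

\subsection{Some tools}
We need two standard facts about bounded holomorphic functions.

\begin{lemma}[Propagation of smallness]\label{lemprop}
Given $\delta,M>0$, there exist $C,\gamma$ with the following property. Let $K\subset\D(M)$ be a connected set containing a straight segment $Z$ of length $1/M$. If $\varphi$ is holomorphic on $K^\delta$, with $|\varphi|\le M$ there and $|\varphi|\le\varepsilon$ on $Z$, then $|\varphi|+|\varphi'|\le C\varepsilon^\gamma$ on $K^{\delta/2}$.
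\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemprop}]
The two-constants theorem gives the bound on a disk centred at the midpoint of $Z$. Apply the three-circles theorem along a chain of boundedly many disks centred on $K$, and then Cauchy's estimate.
\end{proof}

\begin{lemma}[Non-flatness]\label{lemflat}
Given $\sigma,M>0$, there exist $C,c$ and an integer $D$ with the following property. Let $V\subset\D(M)$ be an interval. Let $F$ be real and holomorphic on $V^\sigma$ and increasing on $V^\sigma\cap\R$, with $|F|\le M$ and $\sup_V F'\ge1/M$. Then:
\begin{enumerate}
\item the set $\{x\in V^{\sigma/2}\cap\R:F'(x)\le t\}$ is covered by $D$ intervals of length $Ct^{1/D}$;
\item $|F(Z)|\ge c|Z|^D$ for every interval $Z\subset V^{\sigma/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemflat}]
The derivatives $F'$ form a normal family with no identically zero limit. So $F'=PE$, where $P$ is the monic polynomial, of bounded degree, whose roots are the zeros of $F'$ in $V^{3\sigma/4}$, and $|E|\ge c$ on $V^{\sigma/2}$. This gives (1). Integrating $F'$ gives (2), after increasing $D$.
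\end{proof}

\section{Complex extensions of long iterates}\label{seccomplex}

\subsection{Inverse branches}
For an open interval $J$ and $0<\theta\le\pi/2$, let $D_\theta(J)$ be the union of $J$ and the non-real points at which $J$ subtends an angle greater than $\theta$. Its diameter is at most $C|J|/\theta$. These sets are the hyperbolic neighbourhoods of $J$ in $\C_J=(\C\setminus\R)\cup J$. So a real holomorphic map $\C_J\to\C_{J'}$ sends $D_\theta(J)$ into $D_\theta(J')$. The next lemma is a form of \cite[Lemma 3.3]{dFdM2}.

\begin{lemma}\label{leminverse}
Given $\theta$ and $m$, there exists $\delta>0$ with the following property. Let $J_i=f^{-i}(J_0)$, $0\le i\le j$, be open intervals of length less than $\delta$, with intersection multiplicity at most $m$. Suppose that $J_1,\dots,J_j$ contain no critical point. Then $f^{-j}:J_0\to J_j$ extends to a univalent map $D_\theta(J_0)\to D_{\theta/2}(J_j)$.
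\end{lemma}

\begin{proof}[Proof of Lemma \ref{leminverse}]
Locally $f^{-1}$ is one of finitely many real univalent maps $\varphi$, preceded by a root if we are near a critical value. The root is univalent on $\C_{J_i}$ and does not decrease the subtended angle.

Put $Q(z,w)=(\varphi(z)-\varphi(w))/(z-w)$. Under $\varphi$, the angle that $J=(a,b)$ subtends at $z$ changes by the imaginary part of $\log\big(Q(z,b)/Q(z,a)\big)$. This function of $z$ is real on the real axis and has derivative $O(|J|)$. So on $D_{\theta/2}(J)$ the change is $O(|J||\im z|)=O(|J|^2/\theta)$. The total loss of angle along the orbit is $O(m\delta/\theta)$, which is less than $\theta/2$ for small $\delta$.
\end{proof}

\subsection{Thin neighbourhoods}
The next lemma extends forward iterates through the critical points. It also pulls back an affine approximation of $h$.

\begin{lemma}\label{lemthin}
There exists $\sigma>0$ such that, for all large $k$ and $1\le j\le q_k$, the following holds.
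\begin{enumerate}
\item The map $f^j$ extends holomorphically to $V_k^{\sigma\ell_k}$, and the image has diameter at most $C|f^j(V_k)|$.
\item There is a real symmetric holomorphic map $\Phi$ on $V_k^{\sigma\ell_k}$ with $|\Phi|\le C\ell_k$ and
\[
|\Phi-h|\le C\,\omega\big(|f^j(V_k)|\big)^\gamma\,\ell_k\quad\text{on }V_k .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemthin}]
Enlarge $V_k$ to an open arc $T_0$ by adding an arc of measure $2\delta_{k-1}$ on each side. Put $T_i=f^i(T_0)$ and $W_i=f^i(V_k)$ for $0\le i\le j$. The arcs $T_i$ have bounded intersection multiplicity, and their lengths tend to $0$ uniformly as $k\to\infty$. Each $T_i$ meets boundedly many atoms of $\mathcal P_{k-1}$, while $W_i$ and both components of $T_i\setminus W_i$ contain an atom. By the real bounds, these three pieces are comparable to $T_i$.

Only boundedly many $T_i$ contain a critical point, and $T_0$ is one of them. So we can cut the orbit into boundedly many blocks $T_a\to T_b$, each of them either a single critical step or a run of non-critical steps. We rescale $T_a$ and $T_b$ to unit length.

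For a run, the inverse map is univalent on $D_{\pi/2}(T_b)$ by Lemma \ref{leminverse}. By Koebe's theorem its derivative is comparable to $1$ on a definite neighbourhood of $W_b$. A critical step is $z\mapsto z^e$, up to charts that are asymptotically affine. In both cases, given $\sigma_b>0$, there is a definite $\sigma_a>0$ such that the block maps $W_a^{\sigma_a}$ holomorphically into $W_b^{\sigma_b}$. This proves (1).

For (2) we construct, backwards along the blocks, bounded real holomorphic maps $\Phi_i$ on $W_i^{\sigma_i}$ with $|\Phi_i-h|\le\varepsilon_i$ at real points. We start with an affine map $\Phi_j$ tangent to $h$, for which $\varepsilon_j=C\omega(|W_j|)$. All the $\varepsilon_i$ will tend to $0$ as $k\to\infty$. Since $h$ is asymptotically affine on $T_b$, Lemma \ref{lemprop} shows that $\Phi_b$ is $C^1$-close to an affine map on $W_b^{\sigma_b/2}$.

For a run, put $\Phi_a=g^{-(b-a)}\circ\Phi_b\circ f^{b-a}$, applying Lemma \ref{leminverse} to $g$. Then $\varepsilon_a\le C\varepsilon_b$.

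For a critical step, use the charts of \eqref{root}, with the critical values at $0$. If $0\in W_b^{\sigma_b/4}$, subtract from $\Phi_b$ the constant $\Phi_b(0)=O(\varepsilon_b)$. Whether or not this is the case, $\Phi_b(y)/y$ is now holomorphic and close to a positive constant on $W_b^{\sigma_b/8}$. Put
\[
\Phi_a(z)=z\big(\Phi_b(z^e)/z^e\big)^{1/e}.
\]
At real points $\Phi_a^e-h^e=O(\varepsilon_b)$, so $\varepsilon_a\le C\varepsilon_b^{1/e}$. The last map, $\Phi_0$, is obtained in this way and is therefore symmetric.
\end{proof}

We apply part (1) to $f$ and to $g$, with $j=q_k$. We can then fix $\sigma\in(0,1)$ and $\Lambda\geq2$ such that for all large $k$:
\begin{itemize}
\item $\Lambda^{-1}\le\ell_{k-1}/\ell_k\le\Lambda$;
\item $F_k$ and $G_k$ are holomorphic on $V_k^{\sigma\ell_k}$, and this set and its two images lie in $\D(\Lambda\ell_k)$;
\item the map given by part (2) at level $k+1$ is defined on $V_{k+1}^{\sigma\ell_k}$.
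\end{itemize}
In particular, $F_k'$ and $G_k'$ are uniformly bounded on $V_k^{3\sigma\ell_k/4}$.

\section{Approximate conjugacies}\label{secapprox}

The following definition involves a large constant $R\ge10\Lambda^2$ and a small constant $\eta$. We choose $R$ in Lemma \ref{lemgain}, and afterwards take $\eta$ small enough for finitely many requirements.

\begin{definition}\label{defapprox}
An \emph{$\varepsilon$-conjugacy of level $k$} is a real symmetric holomorphic map $\Phi$ on $\D(R\ell_k)$ such that:
\begin{enumerate}
\item[(i)] $|\Phi-\id|\le\eta\ell_k$;
\item[(ii)] $|\Phi\circ F_i-G_i\circ\Phi|\le\varepsilon\ell_k$ on $Y_i$, for $i=k$ and $i=k+1$;
\item[(iii)] $|\Phi(x_i)-h(x_i)|\le\varepsilon\ell_k$ for all $i\ge k$.
\end{enumerate}
\end{definition}

In this section $k$ is large and, near $0$, we work in units of $\ell_k$.

\subsection{Continuation to the upper half-plane}
Let $0\le j<q_{k+1}$. The arcs $f^{-i}(I_k)$, $0\le i\le j$, have disjoint interiors. So $I_k$ contains an open interval $\hat J$ of length at least $1/(N+1)$ that is free of critical values of $f^j$. Let $J$ be its middle third, and put
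\[
R_1=4\Lambda R,\qquad \delta=\min\Big\{\frac{\sigma}{16},\frac1{12(N+1)}\Big\}.
\]
Let $K$ be the union of $J$, the set $\{|z|\le R_1,\ \im z\ge\sigma/4\}$, and the vertical segment joining that set to the midpoint of $J$. Then
\[
K^{2\delta}\subset D_\theta(\hat J)\cap D_\theta(h(\hat J))\qquad\text{for }\theta=c/R_1^2,
\]
where $c$ does not depend on $R$. By Lemma \ref{leminverse}, once $k$ is large in terms of $R$, the branches $\psi=f^{-j}|\hat J$ and $\tilde\psi=g^{-j}|h(\hat J)$ extend univalently to $K^{2\delta}$.

\begin{lemma}\label{lemgain}
If $R$ is large enough, then for all large $k$ and $j=q_k$ we have $\psi(K^\delta)\subset\D(R)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemgain}]
We have $\psi(\hat J)\subset Y_k$. By Lemma \ref{leminverse}, the branch $f\circ\psi$ maps $K^\delta$ into $D_{\theta/2}(f(\psi(\hat J)))$. Since $f(z)=f(0)+z^d$, this gives $|\psi|^d\le C|Y_k|^d/\theta$, with $C$ independent of $R$. As $d\ge3$, we get $|\psi|\le CR^{2/3}$.
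\end{proof}

We fix such an $R$ from now on.

\begin{lemma}\label{lemtransport}
Given $M$, there exists $\eta_0>0$ such that the following holds for all large $k$. Put $\lambda=|\psi(J)|$. Let $B$ be real and holomorphic on $\psi(K^\delta)$, with image of diameter at most $M\lambda$, and suppose that $|B-h|\le\eta_0\lambda$ on $\psi(J)$. Then $\Phi_1=\tilde\psi^{-1}\circ B\circ\psi$ is defined and holomorphic on $K^{\delta/4}$, and $|\Phi_1-\id|\le1$ there. On $J$ we have $\Phi_1=g^j\circ B\circ\psi$ and
\[
|\Phi_1-h|\le C\lambda^{-1}\sup_{\psi(J)}|B-h| .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemtransport}]
By Koebe's theorem, $|\psi'|\asymp|\tilde\psi'|\asymp\lambda$ on $K^\delta$. On $J$ we have $h\circ\psi=\tilde\psi\circ h$, and therefore
\[
B\circ\psi-\tilde\psi=(B-h)\circ\psi+(\tilde\psi\circ h-\tilde\psi)=O\big((\eta_0+o(1))\lambda\big).
\]
By Lemma \ref{lemprop}, this difference is at most $C(\eta_0+o(1))^\gamma\lambda$ on $K^{\delta/2}$. If $\eta_0$ is small and $z\in K^{\delta/4}$, the one-quarter theorem shows that $B(\psi(z))$ lies in the $\tilde\psi$-image of the disk of radius $\delta/4$ about $z$. This defines $\Phi_1$. The last estimate follows from $\tilde\psi\circ\Phi_1-\tilde\psi\circ h=(B-h)\circ\psi$.
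\end{proof}

\subsection{Continuation to a full disk}
The domain of $\Phi_1$ stays away from most of the real axis. We use the symmetry at the critical point to recover a whole disk.

\begin{lemma}\label{lemglue}
Let $\Phi$ be real, symmetric, holomorphic and bounded by a constant on $V_{k+1}^\sigma$. Let $\Phi_1$ be holomorphic on $K^{\delta/4}$, with $|\Phi_1-\id|\le1$ there and $|\Phi_1-\Phi|\le\varepsilon$ on $J$. Then there is a real symmetric holomorphic map $\Phi_2$ on $\D(2\Lambda R)$ with $|\Phi_2|\le10\Lambda R$ and
\[
|\Phi_2-\Phi|\le C\varepsilon^\gamma\quad\text{on }V_{k+1}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemglue}]
Consider the truncated sector
\[
S=\{\sigma/2\le|z|\le R_1,\ |\arg z-\pi/2|\le\pi/d\}.
\]
Since $d\ge3$, it is contained in $K$. Lemma \ref{lemprop}, applied to the connected set of points of $K$ within $3\sigma/4$ of $V_{k+1}$, gives $|\Phi_1-\Phi|\le C\varepsilon^\gamma$ on $S\cap\{|z|\le3\sigma/4\}$.

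The function $\Phi_1(\zeta z)-\zeta\Phi_1(z)$ is holomorphic near the right radial side of $S$. Since $\Phi$ is symmetric, it is $O(\varepsilon^\gamma)$ on the part of that side where $|z|\le3\sigma/4$. By Lemma \ref{lemprop} it is $O(\varepsilon^\gamma)$ on the whole side.

The sectors $\zeta^iS$ tile an annulus. Define $\Psi(\zeta^iz)=\zeta^i\Phi_1(z)$ for $z\in S$, and
\[
\Phi_2(z)=\frac1{2\pi i}\int_{|w|=R_1}\frac{\Psi(w)}{w-z}\,dw .
\]
This map is symmetric, and it is bounded by $2(R_1+1)$ on $\D(R_1/2)$. For $|z|\le\sigma/4$, apply Cauchy's theorem in each sector to move the contour to $|w|=\sigma/2$. The radial sides contribute the jumps of $\Psi$, which are $O(\varepsilon^\gamma)$. On the inner circle $\Psi=\Phi+O(\varepsilon^\gamma)$. Hence $\Phi_2=\Phi+O(\varepsilon^\gamma)$ on $\D(\sigma/4)$, and then on $V_{k+1}$ by Lemma \ref{lemprop}. Finally, average $\Phi_2(z)$ and $\overline{\Phi_2(\bar z)}$ to obtain a real map.
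\end{proof}

The next lemma restores condition (i), which would otherwise deteriorate from one level to the next.

\begin{lemma}\label{lemrestore}
There exists $\varepsilon_*>0$ such that the following holds for all large $k$. Let $\Phi$ be real, symmetric and holomorphic on $\D(2R)$, with $|\Phi|\le10\Lambda^2R$.
\begin{enumerate}
\item If $|\Phi(x_i)-h(x_i)|\le\varepsilon_*$ for all $i>k$, then $|\Phi-\id|\le\eta$ on $\D(R)$.
\item If $|\Phi-h|\le\varepsilon\le\varepsilon_*$ on $V_{k+1}$, then $\Phi$ is a $C\varepsilon$-conjugacy of level $k$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemrestore}]
Suppose (1) fails along a sequence with $k\to\infty$ and $\varepsilon_*\to0$. Pass to a subsequence along which $\Phi$ converges, and so does $x_{k+i}$ for each $i\ge1$. By \eqref{scales} the limit points are non-zero and accumulate at $0$. The limit map fixes them, because $h\to\id$. So it is the identity, a contradiction.

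For (2), note that $V_{k+1}$ contains $x_i$ for all $i\ge k$, and contains $Y_i\cup F_i(Y_i)$ for $i=k,k+1$. Now use (1), the identity $h\circ F_i=G_i\circ h$, and the bound on $G_i'$.
\end{proof}

\subsection{Approximate conjugacies at deep levels}

\begin{prop}\label{propstart}
For all large $n$ there is a $C\omega(1/q_{n+1})^\gamma$-conjugacy of level $n$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{propstart}]
Put $\varepsilon=\omega(1/q_{n+1})$. One of the atoms $f^j(I_n)$, $1\le j<q_{n+1}$, has length at most $2/q_{n+1}$. For this $j$ the real bounds give $|f^j(V_{n+1})|\le C/q_{n+1}$. In units of $\ell_n$, Lemma \ref{lemthin}(2) provides a bounded real symmetric map $\Phi$ on $V_{n+1}^\sigma$ with $|\Phi-h|\le C\varepsilon^\gamma$ on $V_{n+1}$.

Next choose $0\le j<q_{n+1}$ with $|f^{-j}(I_n)|\le1/q_{n+1}$. Apply Lemma \ref{lemtransport} to the affine map $B$ tangent to $h$ at a point of $\psi(J)$, for which $|B-h|\le C\varepsilon\lambda$ on $\psi(J)$. We obtain $\Phi_1$ with $|\Phi_1-h|\le C\varepsilon$ on $J$. Lemma \ref{lemglue} then gives $\Phi_2$ with $|\Phi_2-h|\le C\varepsilon^\gamma$ on $V_{n+1}$, and Lemma \ref{lemrestore}(2) concludes the proof.
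\end{proof}

\section{Undoing one renormalization}\label{secgate}

The main result of this section is the following.

\begin{prop}\label{propdescent}
There exist $k_0,\varepsilon_0,C,\gamma$ with the following property. If there is an $\varepsilon$-conjugacy of level $k>k_0$ with $\varepsilon\le\varepsilon_0$, then there is a $C\omega(\varepsilon^\gamma)^\gamma$-conjugacy of level $k-1$.
\end{prop}

The difficulty is that $a_k$ may be much larger than $1/\varepsilon$. In that case the relation $F_{k+1}=F_{k-1}\circ F_k^{a_k}$ is useless, since errors grow by a power of $a_k$ along the almost parabolic passage. We shall use instead the critical points of $F_k$ that lie beyond the passage.

Throughout the section we work in units of $\ell_k$, oriented so that $x_k=1$. We write $F=F_k$, $V=V_k$, $V^+=V^{\sigma/2}\cap\R$ and $u=F-\id$. Lemma \ref{lemflat} applies to $F$, because $F(Y_k)=I_k$. Let $D$ be the integer it provides.

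\subsection{Pseudo-orbits}
The function $u$ is positive and has bounded second derivative on $V^{3\sigma/4}\cap\R$. Taylor's formula with increment $\pm\sqrt{u(x)}$, when $u(x)$ is small, gives Glaeser's inequality
\begin{equation}\label{glaeser}
|u'|\le C\sqrt u\quad\text{on }V^+ .
\end{equation}
Moreover, if $[x,F(x)]\subset V^+$, then
\begin{equation}\label{ucomp}
u(F(x))\le Cu(x),\qquad u(y)\ge c\,u(x)^D\quad\text{for all }y\in[x,F(x)].
\end{equation}
The first inequality is the bound on $F'$. The second follows from Lemma \ref{lemflat}(2), since $[y,F(y)]$ contains either the second half of $[x,F(x)]$ or the image of its first half.

\begin{lemma}\label{lempseudo}
Fix $c_1>0$. Let $z_0,\dots,z_m\in V^+$ be an orbit of $F$ with $\max\{u(z_0),u(z_m)\}\ge c_1$. Let $w_0,\dots,w_m\in V^+$ satisfy $|w_{i+1}-F(w_i)|\le\varepsilon$, and put $s_i=|w_i-z_i|/u(z_i)$. Then
\[
s_m\le C(s_0+m^3\varepsilon)\qquad\text{and}\qquad s_0\le C(s_m+m^3\varepsilon)^\gamma ,
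\]
each provided that the quantity in parentheses is less than some $c>0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lempseudo}]
Write $u_i=u(z_i)$, so that $\sum_{i<m}u_i=z_m-z_0\le C$. Fix a small $c_0>0$, and call the index $i<m$ \emph{slow} if $u_i\le c_0$. The number of indices that are not slow is bounded.

For a slow index we have $u_{i+1}=u_i\big(1+u'(z_i)+O(u_i)\big)$, with $u'(z_i)=O(\sqrt{u_i})$ by \eqref{glaeser}. Consequently $|u_{i+1}^{-1/2}-u_i^{-1/2}|\le C$, and
\begin{equation}\label{slow}
F'=\frac{u_{i+1}}{u_i}\big(1+O(u_i)\big)\quad\text{on }[z_i-u_i,z_i+u_i].
\end{equation}
For the other indices, $u_i$ and $u_{i+1}$ are both bounded below, by \eqref{ucomp}. So $u_i^{-1/2}$ changes by a bounded amount at every step, and $u_i\ge c/m^2$ for all $i$.

Suppose $i$ is slow. If $s_i\le1$, then \eqref{slow} gives
\[
s_{i+1}\le(1+Cu_i)s_i+Cm^2\varepsilon .
\]
If $s_{i+1}+\varepsilon/u_{i+1}\le1/2$, then \eqref{slow} and the monotonicity of $F$ give $|w_i-z_i|\le u_i$, and hence
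\[
s_i\le(1+Cu_i)(s_{i+1}+Cm^2\varepsilon).
\]
If $i$ is not slow, then $s_{i+1}\le C(s_i+\varepsilon)$ by the bound on $F'$, and $s_i\le C(s_{i+1}+\varepsilon)^{1/D}$ by Lemma \ref{lemflat}(2). The product of the factors $1+Cu_i$ is bounded. Both estimates follow by induction, forwards for the first and backwards for the second.
\end{proof}

\subsection{Critical points pin down the conjugacy}
Let $\chi$ be a $C^1$ map on $[-2\Lambda,2\Lambda]$ with $\frac12\le\chi'\le2$ and $|\chi-\id|\le2\Lambda\eta$, whose derivative has modulus of continuity $C\omega$. Assume that for $x\in V^{\sigma/4}\cap\R$,
\begin{equation}\label{chi}
|\chi(F(x))-F(\chi(x))|\le\varepsilon,\qquad F'(\chi(x))\le C\big(F'(x)+\varepsilon\big).
\end{equation}
We take $\eta$ so small that $2\Lambda\eta D<\sigma/4$.

\begin{lemma}\label{lemanchor}
Let $p\in V$ be a critical point of $F$ such that $F^{-m}(p)\in V$, where $m\geq1$. Then the interval $[F^{-1}(p),p]$ has length at least $c$, and on it
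\[
|\chi-\id|\le C\Big(\omega(1/m)+\big(m^3\varepsilon^{1/D}\big)^\gamma\Big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemanchor}]
Since $u'(p)=-1$, \eqref{glaeser} gives $u(p)\ge c$. As $F'$ is bounded, $u(F^{-1}(p))\ge c$. Then $u\ge c$ on $[F^{-1}(p),p]$, by \eqref{ucomp}. For the estimate we may assume that $1/m$ and $m^3\varepsilon^{1/D}$ are small, since it is trivial otherwise.

\emph{Step 1: $\chi$ almost fixes $p$.} The points $\chi^i(p)$, $0\le i\le D$, lie in $V^{\sigma/4}$. By \eqref{chi}, we have $F'\le C\varepsilon$ at each of them. By Lemma \ref{lemflat}(1), two of them are within $C\varepsilon^{1/D}$ of each other. The sequence is monotone, so two consecutive ones are. As $\chi'\ge1/2$, we get $|\chi(p)-p|\le C\varepsilon^{1/D}$.

\emph{Step 2: going back to a short fundamental domain.} Put $s(x)=|\chi(x)-x|/u(x)$ and $p_i=F^{-i}(p)$. The map $\chi$ sends orbits in $V$ to $\varepsilon$-pseudo-orbits. So the second estimate of Lemma \ref{lempseudo} gives
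\[
s(p_i)\le t:=C\big(m^3\varepsilon^{1/D}\big)^\gamma\qquad\text{for }0\le i\le m .
\]
Choose $1\le i\le m$ such that $\Delta=[p_i,p_{i-1}]$ has length at most $C/m$. By \eqref{glaeser}, $u\asymp|\Delta|$ on $\Delta$. The map $\chi$ differs from its linear interpolation on $\Delta$ by at most $C|\Delta|\,\omega(|\Delta|)$. Therefore $s\le C(t+\omega(1/m))$ on $\Delta$.

\emph{Step 3: returning to $p$.} We have $F^{i-1}(\Delta)=[F^{-1}(p),p]$. The first estimate of Lemma \ref{lempseudo} carries the bound on $s$ from $\Delta$ to this interval.
\end{proof}

\subsection{The descent}

\begin{proof}[Proof of Proposition \ref{propdescent}]
Let $\Phi$ be an $\varepsilon$-conjugacy of level $k$.

\emph{Step 1: enlarging the domain.} Take $j=q_k$ in \S\ref{secapprox}. Then $\psi(K^\delta)\subset\D(R)$ by Lemma \ref{lemgain}, and $|\psi(J)|\ge c$ because $F'$ is bounded. If $\eta$ is small and $k$ is large, condition (i) allows us to apply Lemma \ref{lemtransport} to $B=\Phi$. For $x\in J$ we have $\psi(x)\in Y_k$, so condition (ii) gives
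\[
\Phi_1(x)=G_k(\Phi(\psi(x)))=\Phi(x)+O(\varepsilon).
\]
Lemma \ref{lemglue} provides a real symmetric map $\Phi_2$ on $\D(2\Lambda R)\supset\D(2R\ell_{k-1})$ with $|\Phi_2-\Phi|\le C\varepsilon^\gamma$ on $V_{k+1}$. In particular $|\Phi_2(x_i)-h(x_i)|\le C\varepsilon^\gamma$ for all $i\ge k$. By Lemma \ref{lemrestore}(1), applied at level $k-1$, the map $\Phi_2$ satisfies (i) at level $k-1$. It also inherits the inequalities (ii) for $i=k$ and $i=k+1$, with error $C\varepsilon^\gamma$. It remains to treat $F_{k-1}$ and $x_{k-1}$.

\emph{Step 2: passing to the real line.} The function $\Phi_2\circ F-G_k\circ\Phi_2$ is holomorphic and bounded on $V^{\sigma/2}$, and small on $Y_k$. By Lemma \ref{lemprop}, it and its derivative are $O(\varepsilon^\gamma)$ on $V^{\sigma/4}$. Put $\chi=h^{-1}\circ\Phi_2$. For small $\eta$ and large $k$, this map has the regularity required in Lemma \ref{lemanchor}. Since $G_k=h\circ F\circ h^{-1}$, it satisfies \eqref{chi} with some $\varepsilon_1=C\varepsilon^\gamma$ in place of $\varepsilon$. We also have
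\begin{equation}\label{nextlevel}
|\chi\circ F_{k+1}-F_{k+1}\circ\chi|\le C\varepsilon_1\quad\text{on }Y_{k+1}.
\end{equation}

\emph{Step 3: the equation for $F_{k-1}$.} Put $m=\lfloor\varepsilon_1^{-1/(6D)}\rfloor$. We claim that there is an interval $Z\subset Y_{k-1}$ of length at least $c$ on which
\begin{equation}\label{claim}
|\chi\circ F_{k-1}-F_{k-1}\circ\chi|\le C\omega(\varepsilon_1^\gamma).
\end{equation}

Suppose first that $a_k\ge m$. Both $0$ and $y_{k-1}$ are critical points of $F$, since $q_{k-1}<q_k$. Moreover $F^{-m}(0)\in I_{k-1}$ and $F^{-m}(y_{k-1})\in Y_{k-1}$, since $m\delta_k\le\delta_{k-1}$. By Lemma \ref{lemanchor}, $|\chi-\id|\le C\omega(\varepsilon_1^\gamma)$ on both of the intervals
\[
Y_k=[F^{-1}(0),0]\qquad\text{and}\qquad Z=[F^{-1}(y_{k-1}),y_{k-1}].
\]
Since $F_{k-1}(Z)=Y_k$ and $F_{k-1}'$ is bounded near $Z$, we obtain \eqref{claim}.

Suppose now that $a=a_k<m$. Put $Z=F^a(Y_{k+1})\subset Y_{k-1}$. Then $F_{k-1}(Z)=I_{k+1}$, so $|Z|\ge c$. For $x\in Y_{k+1}$ and $0\le i\le a$, the points $F^i(x)$ lie in $Y_{k-1}$. Compare the pseudo-orbit $w_i=\chi(F^i(x))$ with the orbit $z_i=F^i(\chi(x))$. Here $s_0=0$. Also $u(z_0)\ge c$ for small $\eta$, because $u\ge c$ on $I_k\supset Y_{k+1}$ by \eqref{ucomp}. Applying Lemma \ref{lempseudo} to longer and longer initial segments, we see that the $z_i$ stay in $V^+$ and that
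\[
|\chi(F^a(x))-F^a(\chi(x))|\le Cm^3\varepsilon_1\le C\varepsilon_1^{1/2}.
\]
With $w=F^a(x)$, \eqref{comb} and \eqref{nextlevel} now give
\begin{align*}
\chi(F_{k-1}(w))=\chi(F_{k+1}(x))&=F_{k-1}\big(F^a(\chi(x))\big)+O(\varepsilon_1)\\
&=F_{k-1}(\chi(w))+O(\varepsilon_1^{1/2}).
\end{align*}
This proves the claim.

\emph{Step 4: conclusion.} By \eqref{claim}, the function $\Phi_2\circ F_{k-1}-G_{k-1}\circ\Phi_2$ is $O(\omega(\varepsilon^\gamma))$ on $Z$. It is holomorphic and bounded on a definite neighbourhood of $V_{k-1}\supset Y_{k-1}$. By Lemma \ref{lemprop} it is $O(\omega(\varepsilon^\gamma)^\gamma)$ on $Y_{k-1}$, which is (ii) for $i=k-1$. Evaluating at $0$, where $\Phi_2(0)=0$ and $G_{k-1}(0)=h(x_{k-1})$, we get (iii) for $i=k-1$.
\end{proof}

\section{Proofs of Theorems \ref{ThmA}, \ref{ThmB} and \ref{ThmC}}\label{secproofs}

All three theorems follow from Proposition \ref{propdescent} and the next lemma.

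\begin{lemma}\label{lemclose}
Let $k$ be large. If there are $\varepsilon$-conjugacies of level $k$ for arbitrarily small $\varepsilon$, then $h$ is real-analytic.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemclose}]
By Montel's theorem there is a $0$-conjugacy $\Phi$ of level $k$. By analytic continuation, $\Phi\circ F_i=G_i\circ\Phi$ on $V_i$ for $i=k,k+1$. The first return map of $f$ to $I_k\cup I_{k+1}$ is $F_{k+1}$ on $I_k\subset V_{k+1}$, and $F_k$ on $I_{k+1}\subset V_k$. Since $\Phi(0)=h(0)$, the maps $\Phi$ and $h$ agree at all returns of $0$. These are dense, so $h=\Phi$ near $0$.

If $h$ is analytic near $f(x)$, then it is analytic near $x$. This is clear at regular points, and follows from \eqref{root} at critical points. Every forward orbit is dense, so $h$ is analytic everywhere.
\end{proof}

When $\omega(t)=t^\alpha$, the error in Proposition \ref{propdescent} can be written as $C_1(\varepsilon/C_1)^{\gamma}$, for suitable $C_1\ge1$ and $\gamma\in(0,1)$. An $\varepsilon_n$-conjugacy of level $n$ thus yields one of level $k_0$ with error
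\[
C_1(\varepsilon_n/C_1)^{\gamma^{\,n-k_0}},
\]
provided that this number is at most $\varepsilon_0$, as the intermediate errors are smaller. By Lemma \ref{lemclose},
\begin{equation}\label{criterion}
\limsup_{n\to\infty}\ \gamma^{\,n}\log(1/\varepsilon_n)=\infty\quad\Longrightarrow\quad h\text{ is real-analytic}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmA}]
We may assume that $\alpha\le1$. Proposition \ref{propstart} gives $\varepsilon_n\le Cq_{n+1}^{-\beta}$ for some $\beta>0$. If $\rho\in\LL$, then $\gamma^{\,n}\log q_{n+1}$ is unbounded for every $\gamma>0$, and \eqref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
For $t\in[0,1]$ put $\Theta_n(t)=\min\{1,\,n\,\omega(t^{1/n})^{1/n}\}$. This function is continuous and non-decreasing, with $\Theta_n(0)=0$ and $\Theta_n(t)\ge t$. Choose $Q_n$ so large that the $(n+1)$-th iterate of $\Theta_n$ at $1/Q_n$ is at most $1/n$. The set
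\[
\LL_\omega=\{\rho:\ q_{n+1}\ge Q_n\text{ for infinitely many }n\}
\]
is residual and depends only on $\omega$.

Let $h\in C^{1+\omega}$ be a conjugacy with $\rho\in\LL_\omega$. For large $n$, the error in Proposition \ref{propstart} is at most $\Theta_n(1/q_{n+1})$, and the error in Proposition \ref{propdescent} is at most $\Theta_n(\varepsilon)$ whenever $\Theta_n(\varepsilon)<1$. If moreover $q_{n+1}\ge Q_n$, we obtain a $(1/n)$-conjugacy of level $k_0$. Lemma \ref{lemclose} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
A $C^1$ conjugacy is determined by the image of $0$, which is a critical point of $g$. So there are finitely many of them, and it suffices to treat one, $h$, of class $C^2$. Let $\gamma$ be as in \eqref{criterion}, for $\omega(t)=t$.

Suppose that $h$ has Gevrey class $s$, and let $\hat h$ be as in \eqref{root} at $p=0$. Put
\[
r=(2R\ell_n)^d,\qquad j=\big\lfloor r^{-1/(2(s-1))}\big\rfloor,
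\]
and let $T$ be the Taylor polynomial of $\hat h$ of degree $j$ at $0$. Its coefficient of order $i$ is at most $L^{i+1}j^{(i-1)(s-1)}$ in modulus, and $rj^{s-1}\le r^{1/2}$. Hence $T(y)/y=\hat h'(0)+O(r^{1/2})$ on $\D(r)$. For large $n$, the remainder satisfies $|T-\hat h|\le e^{-j}$ on $[-r,r]$. The map
\[
\Phi(z)=z\left(\frac{T(z^d)}{\hat h'(0)\,z^d}\right)^{1/d}
\]
is therefore real, symmetric and holomorphic on $\D(2R\ell_n)$, and $|\Phi-h|\le Ce^{-j/d}$ on $V_{n+1}$. By Lemma \ref{lemrestore}(2) it is an $\varepsilon_n$-conjugacy of level $n$, with $\varepsilon_n=Ce^{-j/d}/\ell_n$.

By \eqref{scales}, we have $\log(1/\ell_n)=O(n)$ and $j\ge c\lambda_0^{-nd/(4(s-1))}$. If $s$ is so close to $1$ that $\gamma\lambda_0^{-d/(4(s-1))}>1$, then \eqref{criterion} applies.
\end{proof}

\section{Proofs of Corollaries \ref{coromodels} and \ref{coromeagre}: analytic conjugacy classes}\label{seccoros}

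The $C^1$ statements in both corollaries are the theorem of Khanin and Teplinsky \cite{KT}: two analytic unicritical maps with the same irrational rotation number and the same criticality are $C^1$ conjugate. The remaining statements follow from Theorem \ref{ThmA}, Remark \ref{remarc} and the two propositions below, which hold for every irrational $\rho$.

\subsection{The two standard models}

\begin{prop}\label{propmodels}
The Blaschke product $B$ and the Arnold map with rotation number $\rho$ are not analytically conjugate.
\end{prop}

\begin{proof}[Proof of Proposition \ref{propmodels}]
Let $f$ be the lift of $B$ to $\R$, and let $g$ be the Arnold map, which is entire. Suppose that $h\circ f=g\circ h$, with $h$ holomorphic on a strip around $\R$. We first show that $h$ is entire.

The critical values of $B$ are $0$, $\infty$ and $B(1)$. So for any open interval $J$ free of critical values, the real branch of $f^{-1}$ extends to a map $\C_J\to\C_{f^{-1}(J)}$. Let $J_k$ be the interior of $I_k$, and let $\psi_k$ be the branch of $F_k^{-1}$ on $J_k$. Fix a large $M$ and put $\Omega_k=D_{\ell_k/M}(J_k)$. By the Schwarz lemma, $f\circ\psi_k$ maps $\Omega_k$ into a disk of radius $O(M\ell_k^2)$ about $f(0)$. Hence $\psi_k(\Omega_k)$ shrinks to $0$. For large $k$, the map $g^{q_k}\circ h\circ\psi_k$ is holomorphic on $\Omega_k$, and it equals $h$ on $J_k$ up to an integer. The upper halves of the sets $\Omega_k$ are convex, and for large $M$ and $k$ they contain any given compact subset of the upper half-plane. So $h$ extends to that half-plane, and to $\C$ by reflection.

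Thus $h$ and $g$ induce holomorphic self-maps $H$ and $A$ of $\C^*$, each inducing the identity on the fundamental group. They satisfy $H\circ B=A\circ H$ on $\C^*\setminus\{3,1/3\}$. On a small loop around the zero $z=3$ of $B$, the left-hand side winds once around the origin and the right-hand side does not. This is a contradiction.
\end{proof}

\subsection{Analytic classes are meagre}

\begin{lemma}\label{lemperiodic}
A unicritical circle map $f$ has non-real periodic orbits, invariant under complex conjugation, in every neighbourhood of the circle in $\C/\Z$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemperiodic}]
The interior $J$ of $I_k\cup I_{k+1}$ contains no critical value of $F_k$, and its first $q_k$ preimages have bounded intersection multiplicity. In units of $\ell_k$, the closed sector $S=\{|z|\le M,\ \pi/d\le\arg z\le2\pi/d\}$ lies in $D_\theta(J)$ for $\theta=c/M^2$. For large $k$, Lemma \ref{leminverse} extends the branch $\varphi=f^{-(q_k-1)}|J$ to this domain.

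For $z\in S$, the point $\varphi(\bar z)-f(0)$ lies in the closed lower half-plane. Let $T(z)$ be its $d$-th root with argument in $[\pi/d,2\pi/d]$. As in Lemma \ref{lemgain}, we have $|T|\le CM^{2/3}$. So for large $M$, the map $T$ sends $S$ continuously into itself and has a fixed point $z$. Since $|T(0)|=|y_k|\ne0$, the point $z$ is not real, and it satisfies $F_k(z)=\bar z$. By Lemma \ref{leminverse}, its orbit tends to the circle as $k\to\infty$.
\end{proof}

\begin{prop}\label{propmeagre}
Every analytic conjugacy class is meagre in $\mathcal T_\rho$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{propmeagre}]
Fix $f$. Let $\Sigma_m$ be the set of $g\in\mathcal T_\rho$ for which $h\circ g=f\circ h$, with $h$ holomorphic and $|h'|\le m$ on $\{|\im z|<1/m\}$, and $h'\ge1/m$ on $\R$. These sets are closed by Montel's theorem, and their union is the class of $f$.

Suppose that $g$ is an interior point of $\Sigma_m$. There is a strip on which, for all maps of $\Sigma_m$ near $g$, the corresponding $h$ has non-zero derivative and the conjugacy equation holds. By Lemma \ref{lemperiodic}, $g$ has a non-real periodic orbit $O=\bar O$ in this strip. We take $O$ so close to the circle that it contains no critical point. Let $n$ be its period. The real trigonometric polynomial
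\[
P(z)=\prod_{o\in O,\ \im o>0}\big(\cosh(2\pi\im o)-\cos2\pi(z-\re o)\big)
\]
is positive on $\R$ and has simple zeros on $O$. Choose a real trigonometric polynomial $Q$ such that $(PQ)'=1$ on $O$, and put
\[
g_{s,t}=(\id+sPQ+tP^2)\circ g .
\]
For $|t|\ge C|s|$, the perturbation has the sign of $t$ on $\R$. So for each small $s$ there is $t=O(s)$ such that $g_{s,t}$ has rotation number $\rho$, and then $g_{s,t}\in\Sigma_m$. The orbit $O$ is still periodic, and its multiplier has been multiplied by $(1+s)^n$. Hence the holomorphic extension of $f$ has periodic orbits with uncountably many different multipliers, which is impossible. So every $\Sigma_m$ is nowhere dense.
\end{proof}

\end{document}
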